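\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cE}{\mathcal E}
\newcommand{\sM}{\mathscr M}
\newcommand{\sC}{\mathscr C}
\newcommand{\GL}{\mathrm{GL}^+}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\weakto}{\rightharpoonup}
\newcommand{\step}[1]{\smallskip\par{\it #1}}

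\title{Stochastic homogenization and quasiconvexity\\ in planar nonlinear elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove almost sure $\Gamma$-convergence for stationary, ergodic energies of two-dimensional nonlinear elasticity that are infinite for $\det\nabla u\le0$ and blow up as $\det\nabla u\downarrow0$. The limit is given by the multi-cell formula. The theorem covers the displacement problem for a large class of growth conditions, including compressible neo-Hookean composites, and arbitrary boundary conditions under the growth conditions of Ball's invertibility theorem. For homogeneous materials it shows that $W^{1,p}$-quasiconvexity implies weak lower semicontinuity and the existence of minimizers. The main tool is a cut-off for orientation-preserving Sobolev maps, obtained by lifting them through a branched covering of the sphere.
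\end{abstract}

\setlength{\parindent}{0pt}
\setlength{\parskip}{3pt}
\tableofcontents

\section{Introduction}

In this paper we prove a stochastic homogenization theorem for planar nonlinear elasticity with the \textit{physical} growth condition, i.e., for nonconvex stored energies that exclude a reversal of orientation and blow up under total compression. For a homogeneous material the theorem says that $W^{1,p}$-quasiconvexity suffices for the existence of minimizers. Both results rest on a new method for changing the boundary values of an orientation-preserving Sobolev map at a small cost in energy.
\medskip

A random medium with microstructure of size $\eps>0$ is modelled by the functional
\begin{equation}\label{eq:energy}
\cE^\omega_\eps(u)=\int_QW\big(\tau_{\frac x\eps}\omega,\nabla u(x)\big)\,dx,
\end{equation}
where $Q$ is open and bounded and $\tau$ is an ergodic group of shifts on a probability space. For convex integrands of $p$-growth, almost sure (\textit{quenched}) $\Gamma$-convergence goes back to Dal Maso and Modica \cite{DM}. Heida, Neukamm and Varga \cite{HNV} treat convex problems by stochastic two-scale convergence, and use Young measures to pass from homogenization in the \textit{mean} to quenched statements. As they point out, two-scale methods are not adapted to nonconvex problems. For nonconvex integrands of $p$-growth the limit was identified by Braides \cite{Braides} and M\"uller \cite{Muller} in the periodic case, and by Messaoudi and Michaille \cite{MM} in the random case. Its integrand is given by the multi-cell formula
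\begin{equation}\label{eq:cell}
W_{\hom}(F)=\lim_{R\to\infty}\frac1{|B_R|}\inf\Big\{\int_{B_R}W(\tau_x\omega,F+\nabla\varphi)\,dx\,:\,\varphi\in W^{1,p}_0(B_R)\Big\}.
\end{equation}

The main motivation for the nonconvex theory is elasticity. There, however, one requires
\begin{equation}\label{eq:phys}
W(\omega,F)=\infty\ \text{ if }\det F\le0,\qquad W(\omega,F)\to\infty\ \text{ as }\det F\downarrow0,
\end{equation}
which is incompatible with $p$-growth. The difficulty is the following. To compare a deformation $u$ with the competitors in \eqref{eq:cell}, one has to join it to a nearby affine map $\ell$ across a thin layer. The usual interpolation $\chi u+(1-\chi)\ell$ need not preserve orientation, however close $u$ is to $\ell$ in the uniform norm. This obstacle appears in two lines of research.
\begin{itemize}
\item In \textit{homogenization}, the polynomial upper bound has been relaxed to bounds by convex functions, see \cite{AM,DG} and the recent work \cite{APS}. The domain of the integrand is then convex, which rules out \eqref{eq:phys}. Integrands that are singular on $\{\det F=0\}$ but finite for $\det F<0$ are treated in \cite{ALM}. Neukamm and Sch\"affner \cite{NS} admit \eqref{eq:phys} and study periodic composites under small loads. To our knowledge no $\Gamma$-convergence theorem is available for general composites whose energy is finite exactly on $\{\det F>0\}$, even in the periodic, planar case.
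\item In the theory of \textit{lower semicontinuity}, Ball's existence theorem \cite{Ball77} requires polyconvexity, a property that can be lost in homogenization \cite{Barchiesi}. Ball and Murat \cite{BM} showed that $W^{1,p}$-quasiconvexity is necessary for lower semicontinuity and conjectured that it is sufficient for continuous, extended-valued integrands. Existence of minimizers for quasiconvex energies with \eqref{eq:phys} is Problem~1 in \cite{Ball02}. Conti and Dolzmann \cite{CD} identify the relaxation when the quasiconvex envelope is polyconvex. In the plane, cut-off methods are known for sequences that are uniformly bi-Lipschitz \cite{BKr} or uniformly quasiconformal \cite{BKa}, but such bounds do not follow from finite energy. The lower semicontinuity theorems of \cite{AFGKK} assume a strengthened form of quasiconvexity, and the Young measure characterization of \cite{KRW} concerns exponents below the dimension.
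\end{itemize}

We remove this obstacle in two dimensions. We assume that $W$ is comparable to a deterministic, quasiconvex function $\Phi$ that satisfies \eqref{eq:phys}, grows at least quadratically, and changes in a controlled way when its argument is multiplied by a bounded matrix with bounded inverse. Our results are as follows.
\begin{itemize}
\item Almost surely, $\cE^\omega_\eps$ with prescribed boundary displacement $\Gamma$-converges to $\int_QW_{\hom}(\nabla u)\,dx$. If $\Phi$ also controls the inverse deformation, as $|F|^p+(\det F)^{-\beta}$ does for $\frac2p+\frac1\beta<1$, then no boundary condition is needed. See Theorem~\ref{T:main}, and Corollary~\ref{C:min} for minimizers and convergence in the mean.
\item In the same two situations, $W^{1,p}$-quasiconvexity implies weak lower semicontinuity, and the relaxation is given by the quasiconvex envelope; see Corollary~\ref{C:lsc}. For these planar energies this proves the conjecture of Ball and Murat. It also solves Ball's problem for them, with quasiconvexity understood in the $W^{1,p}$ sense.
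\end{itemize}

The cut-off (Theorem~\ref{T:cut}) involves no interpolation. We regard the deformation as a map of the sphere and lift it through a branched covering of the sphere by the hyperbolic disc. The central sheet fills almost all of the disc, and on it the lift is essentially the given map. The remaining thin layer is tiled by infinitely many small, almost conformal copies of the map. The copies shrink towards the boundary, so the lift is the identity there, and their total energy is proportional to the area of the layer. The idea of lifting a homeomorphism to hyperbolic space in order to make it the identity at infinity is due to Sullivan \cite{Sullivan}, building on Kirby's torus trick \cite{Kirby}; see also \cite{TV}. That construction fills a puncture by a Schoenflies argument, which composes the map with its inverse and therefore does not preserve integral bounds. We use branch points instead, so that only the map itself appears.

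This requires a deformation that is defined on the whole sphere, which a Dirichlet condition provides. For other boundary conditions we prove an extension theorem with energy bounds (Theorem~\ref{T:ext}). It iterates the lifting so that the region where the map is not yet admissible shrinks superexponentially. The arguments are specific to two dimensions, and they do not cover incompressible materials. We also do not decide whether Lipschitz test functions suffice in \eqref{eq:cell}.
\medskip

\textbf{Structure of the paper.} Section~\ref{S:setting} fixes the setting and collects standard facts. Section~\ref{S:cut} is deterministic and contains the lifting construction, the cut-off theorem and the extension theorem. Section~\ref{S:hom} contains the homogenization theorem and its consequences.

\section{Random media and orientation-preserving maps}\label{S:setting}

\begin{assumption}\label{A:prob}
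$(\Omega,\mathcal F,P)$ is a complete probability space, and $\{\tau_x\}_{x\in\R^2}$ is a jointly measurable, measure-preserving and ergodic action of $\R^2$ on $\Omega$.
\end{assumption}

We write $\langle\cdot\rangle$ for the expectation. The only probabilistic tool is the following theorem.

\begin{thm}[Subadditive ergodic theorem, \cite{AK,DM}]\label{T:erg}
For bounded open $U\subset\R^2$ let $m(\cdot,U)$ be a random variable with $0\le m(\omega,U)\le C|U|$ and $m(\tau_x\omega,U)=m(\omega,U+x)$. Suppose that $m(\omega,U)\le\sum_im(\omega,U_i)$ whenever finitely many disjoint open sets $U_i\subset U$ cover $U$ up to a null set. Then there is a constant $\bar m$ such that, almost surely, $t^{-2}m(\omega,tU)\to\bar m|U|$ as $t\to\infty$ for all open squares $U$ with sides parallel to the axes.
\end{thm}

\textbf{Growth conditions.} We identify $\R^2$ with $\C$ and write $B_r(x)$ for open discs, $B_r=B_r(0)$. Let $\GL=\{F\in\R^{2\times2}:\det F>0\}$. With $|\cdot|$ the operator norm, we set $[A]=\max\{|A|,|A^{-1}|\}$ for $A\in\GL$. The letters $c,C$ denote positive constants that may change from line to line, and $\simeq$ means comparability up to such constants. The following is assumed throughout.

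\begin{assumption}\label{A:Phi}
Let $2\le p<\infty$ and let $\Phi:\R^{2\times2}\to[1,\infty]$ be continuous. There is $C_0$ such that:
\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} $\Phi(F)<\infty$ if and only if $F\in\GL$, and $|F|^p\le C_0\Phi(F)$ for all $F$.
\item\label{G2} $\Phi(AFB)\le C_0([A][B])^{C_0}\,\Phi(F)$ for all $A,B,F\in\GL$.
\end{enumerate}
\end{assumption}

Where stated, we assume in addition:
\begin{enumerate}[label=(G\arabic*),start=3]
\item\label{G3} $p>2$, and there is $q>2$ with $|F^{-1}|^q\det F\le C_0\Phi(F)$ for all $F\in\GL$.
\end{enumerate}

\begin{remark}[Examples]
For smooth $\Phi$, condition \ref{G2} follows by integration from the stress bounds $|D\Phi(F)F^T|+|F^TD\Phi(F)|\le C\Phi(F)$ considered in \cite{Ball02}. The compressible neo-Hookean energy
\[
\Phi(F)=1+\big(\operatorname{tr}F^TF-2-2\log\det F\big)+(\det F-1)^2
\]
satisfies \ref{G1} and \ref{G2} with $p=2$. The function $1+|F|^p+(\det F)^{-\beta}$ satisfies \ref{G1} and \ref{G2} for all $p\ge2$ and $\beta>0$. By Young's inequality it satisfies \ref{G3} if $\frac2p+\frac1\beta<1$. Condition \ref{G3} is the integrability hypothesis under which Ball \cite{Ball81} shows that deformations are homeomorphisms. Both examples are polyconvex.
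\end{remark}

\textbf{Maps with positive Jacobian.} We always work with continuous representatives.

\begin{prop}[{\cite{VG}, \cite[Chapter 5]{FG}}]\label{P:facts}
Let $U\subset\R^2$ be open and let $u\in W^{1,2}(U;\R^2)$ satisfy $\det\nabla u>0$ a.e.
\begin{enumerate}[label=(\roman*)]
\item $u$ is continuous. Its modulus of continuity on a compact subset of $U$ depends only on that subset, on $U$ and on $\|\nabla u\|_{L^2}$.
\item $u$ is differentiable a.e. Images and preimages of null sets are null, and the area formula holds.
\item If $U'\Subset U$ is open, then a.e.\ $y\notin u(\partial U')$ has exactly $\deg(u,U',y)$ preimages in $U'$.
\end{enumerate}
\end{prop}

\begin{lemma}\label{L:limit}
Let $u_n\weakto u$ in $W^{1,2}(U;\R^2)$ and $\sup_n\int_U\Phi(\nabla u_n)\,dx<\infty$. Then $u_n\to u$ locally uniformly and $\det\nabla u>0$ a.e.
\end{lemma}
\begin{proof}
The first claim follows from Proposition~\ref{P:facts}(i). The nonnegative functions $\det\nabla u_n$ converge to $\det\nabla u$ as distributions, hence as measures. Thus $\det\nabla u\ge0$, and the integrals over discs $B\Subset U$ converge. Along a subsequence $\Phi(\nabla u_n)\,dx\overset*\weakto\nu$. The sublevel sets of $\Phi$ are compact subsets of $\GL$, so $\theta(t):=\inf\{\Phi(F):\det F\le t\}\to\infty$ as $t\downarrow0$. If the mean of $\det\nabla u$ over $B$ is less than $t$, then for large $n$ we have $\det\nabla u_n\le2t$ on half of $B$, whence $\nu(\overline B)\ge\frac12\theta(2t)|B|$. So $\nu$ has infinite density at each Lebesgue point of $\det\nabla u$ with value zero. Such points form a null set.
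\end{proof}

\textbf{Maps of the sphere.} Let $\Sp=\C\cup\{\infty\}$ carry the metric $|dy|/(1+|y|^2)$, with distance $d$ and area measure $\sigma$. For a map into $\Sp$ we write $Df$ for the differential in positively oriented orthonormal frames, and $\Phi(Df)$ for the maximum over all choices of frames. By \ref{G2} the choice of frames only matters up to a constant factor. We set
\[
\sM:=\Big\{f\in W^{1,p}(\Sp;\Sp)\text{ continuous and of degree one}\,:\,I(f):=\int_\Sp\Phi(Df)\,d\sigma<\infty\Big\}.
\]
We call $x$ \textit{simple} for $f$ if $f^{-1}(f(x))=\{x\}$. If $f\in W^{1,2}(\Sp;\Sp)$ is continuous, has degree one, and $\det Df>0$ a.e., then a.e.\ point is simple. This follows from Proposition~\ref{P:facts} in charts.

We often compose a Sobolev map $f$ on the left with a bi-Lipschitz map. The chain rule then holds a.e.\ on $\{\det Df\ne0\}$, because $\det Df=0$ a.e.\ on the preimage of a null set. The resulting bound on the norm of the differential holds a.e.\ without restriction.

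\section{Cutting off orientation-preserving maps}\label{S:cut}

In Section~\ref{S:lift} we describe the lifting construction. Section~\ref{S:cutthm} applies it to change boundary values, and Section~\ref{S:ext} uses it to extend a deformation from a disc to the sphere.

\subsection{Branched coverings and lifts}\label{S:lift}

Let $\D=B_1$, and let $d_h$ be the distance of the hyperbolic metric $|dz|/(1-|z|^2)$. Let $E\subset B_3$ be a finite set with at least five points. By the uniformization theorem for orbifolds \cite[Appendix E]{Milnor}, there are a cocompact discrete group $G$ of conformal automorphisms of $\D$ and a holomorphic map $\alpha$ of $\D$ onto $\Sp$ with the following properties. The fibres of $\alpha$ are the orbits of $G$, its local degree is two on $\alpha^{-1}(E)$, and it is a covering map over $\Sp\setminus E$.

We remove the degeneracy of $\alpha'$ at the critical points by a radial stretching. Let $0<\eta\le\frac1{10}$ be at most a quarter of the smallest distance between two points of $E$, and put
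\[
b(y):=\max\big\{1,(\eta/\dist(y,E))^{1/2}\big\}.
\]
Let $\varsigma:\Sp\to\Sp$ be given by $\varsigma(y)=e+b(y)(y-e)$ on $B_\eta(e)$, $e\in E$, and by the identity elsewhere. We define
\[
a:=\varsigma\circ\alpha,\qquad\lambda:=\frac{b(\alpha)\,|\alpha'|}{1+|a|^2},\qquad\Lambda(z):=(1-|z|^2)\lambda(z).
\]
The critical points and the poles of $\alpha$ are simple, so $\lambda$ extends to a positive continuous function on $\D$. The map $a:\D\to\Sp$ is locally Lipschitz, and locally bi-Lipschitz away from the critical points. Almost everywhere $\det Da>0$, and the singular values of $Da$ are $\lambda$ and either $\lambda$ or $\lambda/2$. Hence $a$ multiplies hyperbolic length by a factor between $\Lambda/2$ and $\Lambda$.

The function $\Lambda$ is $G$-invariant. It is therefore bounded above and below, and uniformly continuous with respect to $d_h$. Moreover,
\begin{equation}\label{eq:ratio}
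\frac{\lambda(z)}{\lambda(z')}\le e^{2d_h(z,z')}\,\frac{\Lambda(z)}{\Lambda(z')}.
\end{equation}
For continuous $\psi:\D\to[0,1]$ we define $\psi_*:\Sp\to[0,\infty)$ by
\[
\psi_*(a(z)):=\sum_{\gamma\in G}\frac{\psi(\gamma z)}{\lambda(\gamma z)^2}=\frac1{\lambda(z)^2}\sum_{\gamma\in G}\psi(\gamma z)|\gamma'(z)|^2.
\]
The Poincar\'e series $\sum_\gamma|\gamma'|^2$ converges locally uniformly, so $\psi_*$ is continuous. By a change of variables, every Borel function $\xi\ge0$ satisfies
\begin{equation}\label{eq:weight}
\int_\Sp\xi\,\psi_*\,d\sigma\le\int_\D(\xi\circ a)\,\psi\,dz\le2\int_\Sp\xi\,\psi_*\,d\sigma.
\end{equation}

The next lemma lifts maps that are close to the identity, except possibly on one disc. That exception is needed only in Section~\ref{S:ext}.

\begin{lemma}[Lifting]\label{L:lift}
There is an absolute constant $c_0>0$ with the following property. Let $0<\kappa\le c_0\eta$, and let $f\in W^{1,p}(\Sp;\Sp)$ be continuous with $f^{-1}(e)=\{e\}$ for all $e\in E$. Let $\Delta'\subset\Delta$ be both empty, or a closed and an open spherical disc. Suppose that $\Delta$ misses the discs $B_\eta(e)$, that it contains $f(\Delta')$ and the closed $\kappa$-neighbourhood of $\Delta'$, and that
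\[
d(f(y),y)\le\kappa\qquad\text{for all }y\notin\Delta'.
\]
Then there is a continuous map $\tilde f:\D\to\D$ that commutes with $G$ and satisfies $a\circ\tilde f=f\circ a$, such that:
\begin{enumerate}[label=(\roman*)]
\item If $a(z)\notin\Delta'$, then $d_h(z,\tilde f(z))\le C\kappa/\min\Lambda$, and $\tilde f(z)$ depends only on $f|_{\Sp\setminus\Delta'}$.
\item If $a(z)\in\Delta'$, then $\tilde f(z)=\phi(f(a(z)))$, where $\phi$ is the branch of $\alpha^{-1}$ on $\Delta$ with $\phi(a(z))=z$.
\item Extended by the identity, $\tilde f$ is a continuous $W^{1,p}$ map of $\Sp$. In $\D$ the chain rule gives
\begin{equation}\label{eq:chain}
\nabla\tilde f(z)=\frac{\lambda(z)}{\lambda(\tilde f(z))}\,A(z)\,Df(a(z))\,B(z)\qquad\text{with }[A(z)],[B(z)]\le2.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\kappa'=10^3\kappa$ and take $c_0$ so small that $2\kappa'<\eta$. On the punctured disc $0<|y-e|\le\kappa'$ the quotient $(f(y)-e)/(y-e)$ does not vanish. On the boundary circle it is within $\frac1{10}$ of $1$. So it has a continuous logarithm $\theta(y)$ that is the principal one on that circle. For $y\notin E$ we join $y$ to $f(y)$ in $\Sp\setminus E$ by the following path:
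\begin{itemize}
\item the spiral $t\mapsto e+(y-e)\exp(t\theta(y))$, if $0<|y-e|\le\kappa'$;
\item any path in $\Delta$, if $y\in\Delta'$;
\item the shortest geodesic, for all other $y$.
\end{itemize}
On the boundaries between these regions, the two prescriptions give paths that are homotopic in $\Sp\setminus E$. Let $\tilde f(z)$ be the endpoint of the lift, starting at $z$, of the path attached to $y=a(z)$. At critical points put $\tilde f(z)=z$. Then $\tilde f$ commutes with $G$, satisfies $a\circ\tilde f=f\circ a$, and is continuous away from the critical points. The spiral stays within distance $\max\{|y-e|,|f(y)-e|\}$ of $e$, which gives continuity at the critical points.

Property (ii) holds by construction. For geodesic paths, (i) follows by comparing lengths. For spirals, $z$ and $\tilde f(z)$ lie in the same component of $a^{-1}(B_{2\kappa'}(e))$. Every point of this component is joined to its critical point by the lift of a radial segment, and (i) follows again.

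By (i), (ii) and the Schwarz lemma, $d_h(z,\tilde f(z))$ is bounded on $\D$. Hence $\tilde f$ extends continuously by the identity, and the scalar factor in \eqref{eq:chain} is bounded by \eqref{eq:ratio}. Since $f^{-1}(E)=E$, the map $\tilde f$ takes noncritical points to noncritical points. Near such a point $\tilde f=a^{-1}\circ f\circ a$ with a bi-Lipschitz local inverse, which gives \eqref{eq:chain}. By \eqref{eq:weight}, $\nabla\tilde f\in L^p(\D)$. Finally, a discrete subset of $\D$ and the circle $\partial\D$ are removable for continuous maps with gradient in $L^p$.
\end{proof}

\subsection{The cut-off theorem}\label{S:cutthm}

\begin{thm}[Cut-off]\label{T:cut}
Let $f_k\in\sM$ converge uniformly to the identity. Suppose that, for some $M<\infty$,
\begin{equation}\label{eq:density}
\limsup_{k\to\infty}\int_\Sp\varphi\,\Phi(Df_k)\,d\sigma\le M\int_\Sp\varphi\,d\sigma\qquad\text{for all continuous }\varphi\ge0.
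\end{equation}
Let $0<\delta<\frac14$. Then for large $k$ there are $v_k\in\sM$, converging uniformly to the identity, such that
\[
v_k=f_k\ \text{ in }B_{1-\delta},\qquad v_k=\id\ \text{ outside }B_1,\qquad\limsup_{k\to\infty}\int_{B_1\setminus B_{1-\delta}}\Phi(\nabla v_k)\,dx\le CM\delta.
\]
The constant $C$ depends only on $\Phi$.
\end{thm}
{\it (The proof is given in Section~\ref{S:p1}.)}\smallskip

The hypotheses are met after blowing up a sequence of bounded energy at almost any point. The cut-off can then be carried out towards the outside or towards the inside.

\begin{prop}[Replacement by affine maps]\label{P:blow}
Let $u_n\in\sM$ converge uniformly to $u$, and suppose that $\Phi(Du_n)\,\sigma\overset*\weakto\nu$ for a finite measure $\nu$. Then for a.e.\ $x_0\in\R^2$ the map $u$ is differentiable at $x_0$, $F:=\nabla u(x_0)\in\GL$, and there is a constant $C(x_0)$ for which the following holds.

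Let $\ell(x)=u(x_0)+F(x-x_0)$ and $r_k\downarrow0$. Let $n_k\to\infty$ sufficiently fast, and let $0<\delta<\frac14$. Denote by $D_k^-$, $D_k$, $D_k^+$ the discs centred at $x_0$ with radii $(1-\delta)r_k$, $r_k$, $r_k/(1-\delta)$. Then for large $k$ there are
\begin{enumerate}[label=(\roman*)]
\item $v_k\in\ell+W^{1,p}_0(D_k;\R^2)$ with $v_k=u_{n_k}$ in $D_k^-$ and $\int_{D_k\setminus D_k^-}\Phi(\nabla v_k)\,dx\le C(x_0)\delta r_k^2$;
\item $v_k'\in u_{n_k}+W^{1,p}_0(D_k^+;\R^2)$ with $v_k'=\ell$ in $D_k$ and $\int_{D_k^+\setminus D_k}\Phi(\nabla v'_k)\,dx\le C(x_0)\delta r_k^2$.
\end{enumerate}
\end{prop}
{\it (The proof is given in Section~\ref{S:p1}.)}

\subsubsection{Proofs}\label{S:p1}

\begin{proof}[Proof of Theorem~\ref{T:cut}]
{\it Step 1. (A covering with a large central sheet).}
For $N\ge5$ let $P_N\subset\D$ be a regular hyperbolic $N$-gon with right angles, centred at $0$. Its inradius tends to infinity with $N$. Let $\alpha_N:P_N\to\D$ be the Riemann map with $\alpha_N(0)=0$ and $\alpha_N'(0)>0$. By the Schwarz lemma and Montel's theorem, $\alpha_N\to\id$ locally uniformly in $\D$.

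The reflections in the sides of $P_N$ generate a tiling of $\D$, in which four tiles meet at each vertex. Schwarz reflection extends $\alpha_N$ to a map $\D\to\Sp$ with the properties listed in Section~\ref{S:lift}. Its group $G$ consists of the orientation-preserving elements of the reflection group. Its branch set $E_N\subset\partial\D$ consists of the images of the vertices.

Fix a smooth cut-off function $\chi$ with $\chi=1$ on $B_{1-\delta/2}$ and support in $B_{1-\delta/4}$. Take $\alpha=\zeta\alpha_N$ and $E=\zeta E_N$, with $N$ large and $\zeta\in\C$ within $\delta/100$ of $1$, such that
\[
H:=\id+\chi\,(\alpha-\id)\qquad\text{satisfies}\qquad\|H-\id\|_{C^1}\le\delta/100.
\]
Almost every point is simple for all $f_k$. We may therefore choose $\zeta$ so that every $e\in E$ is simple for all $f_k$. Fix an admissible $\eta\le\delta/100$. Then $a=\alpha=H$ on $B_{1-\delta/2}$. These objects do not depend on $k$.

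\step{Step 2. (Lifting).}
For large $k$ choose diffeomorphisms $T_k$ of $\Sp$, supported in the discs $B_\eta(e)$, with $T_k(f_k(e))=e$ for $e\in E$ and $T_k\to\id$ in $C^1$. Since the points of $E$ are simple, $(T_k\circ f_k)^{-1}(e)=\{e\}$. Let $w_k$ be the lift of $T_k\circ f_k$ from Lemma~\ref{L:lift}, with $\Delta=\emptyset$. Then $\sup_zd_h(z,w_k(z))\to0$. By \eqref{eq:ratio} and the uniform continuity of $\Lambda$, the quotient $\lambda(z)/\lambda(w_k(z))$ tends to $1$ uniformly in $\D$. So \eqref{eq:chain} and \ref{G2} give, for large $k$,
\[
\Phi(\nabla w_k)\le C\,\Phi(Df_k)\circ a\qquad\text{a.e.\ in }\D.
\]
Here $C$ depends only on $\Phi$; in particular it does not depend on $N$ or $\eta$.

Let $\psi:\D\to[0,1]$ be continuous, with $\psi=1$ outside $B_{1-2\delta}$ and $\psi=0$ in $B_{1-3\delta}$. We use the upper bound in \eqref{eq:weight}, then \eqref{eq:density} with $\varphi=\psi_*$, and then the lower bound in \eqref{eq:weight} with $\xi=1$. This yields
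\begin{equation}\label{eq:layer}
\limsup_{k\to\infty}\int_{\D\setminus B_{1-2\delta}}\Phi(\nabla w_k)\,dz\le CM\int_\Sp\psi_*\,d\sigma\le CM\int_\D\psi\,dz\le CM\delta.
\end{equation}

\step{Step 3. (Conclusion).}
Set $v_k:=H\circ w_k\circ H^{-1}$. Then $v_k\to\id$ uniformly and $v_k=\id$ outside $B_1$. Let $x\in B_{1-\delta}$ and $z=H^{-1}(x)$. For large $k$, uniformly in $x$, both $z$ and $w_k(z)$ lie in $B_{1-\delta/2}$, and $f_k(x)$ lies outside the support of $T_k$. Hence
\[
v_k(x)=a(w_k(z))=T_k(f_k(a(z)))=f_k(x).
\]
The energy bound follows from \eqref{eq:layer} and \ref{G2}, since $H^{-1}(B_1\setminus B_{1-\delta})\subset\D\setminus B_{1-2\delta}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:blow}]
{\it Step 1. (Choice of the point).}
The limit $u$ belongs to $W^{1,p}(\Sp;\Sp)$ and has degree one. By Lemma~\ref{L:limit} in charts, $\det Du>0$ a.e. Hence a.e.\ $x_0\in\R^2$ has the following properties: $y_0:=u(x_0)\neq\infty$; $u$ is differentiable at $x_0$ with $F\in\GL$; $x_0$ is simple for $u$; and
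\begin{equation}\label{eq:leb}
|\nu-\nu_0\sigma|(B_r(x_0))=o(r^2)\qquad\text{for some number }\nu_0<\infty.
\end{equation}
Fix such a point, and let constants depend on it. We have $d(u(x),y_0)\simeq d(x,x_0)$ for all $x\in\Sp$. Near $x_0$ this follows from differentiability. Away from $x_0$ it follows from compactness, because $x_0$ is simple. Consequently, if $r\le1$ and $\sup d(u_n,u)\le r^2$, then
\begin{equation}\label{eq:comp}
r+d(u_n(x),y_0)\simeq r+d(x,x_0)\qquad\text{for all }x\in\Sp.
\end{equation}

\step{Step 2. (Blow-up on the sphere).}
The affine maps $S_r(x)=(x-x_0)/r$ and $S_r'(y)=F^{-1}(y-y_0)/r$ extend to bi-Lipschitz maps of $\Sp$. The singular values of $DS_r(x)$ and of $DS'_r(y)$ are comparable to
\[
\frac r{r^2+d(x,x_0)^2}\qquad\text{and}\qquad\frac r{r^2+d(y,y_0)^2},
\]
respectively. Put $f_{r,n}:=S_r'\circ u_n\circ S_r^{-1}\in\sM$. By \eqref{eq:comp} the two scale factors cancel up to a constant, so \ref{G2} gives $\Phi(Df_{r,n})\circ S_r\le C\Phi(Du_n)$. Let $J_r=\det DS_r$. For continuous $\varphi\ge0$ we obtain
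\[
\limsup_{n\to\infty}\int_\Sp\varphi\,\Phi(Df_{r,n})\,d\sigma\le C\int_\Sp(\varphi\circ S_r)J_r\,d\nu\le C\nu_0\int_\Sp\varphi\,d\sigma+C\|\varphi\|_\infty\int_\Sp J_r\,d|\nu-\nu_0\sigma|.
\]
Since $J_r\le Cr^2(r^2+d(\cdot,x_0)^2)^{-2}$, a decomposition into dyadic annuli and \eqref{eq:leb} show that the last integral vanishes as $r\to0$. Using a countable dense family of functions $\varphi$, we conclude that $f_k:=f_{r_k,n_k}$ satisfies \eqref{eq:density} with $M=C\nu_0$, provided $n_k\to\infty$ fast enough. We also require $\sup d(u_{n_k},u)\le r_k^2$.

By differentiability, $f_k\to\id$ uniformly on bounded sets. By \eqref{eq:comp}, for each large $R$ and all large $k$ we have $|f_k|\ge cR$ outside $B_R$. Hence $f_k\to\id$ uniformly on $\Sp$.

\step{Step 3. (Conclusion).}
Theorem~\ref{T:cut} for $f_k$ gives (i), after undoing the affine changes of variables. The map $\iota(z)=1/z$ is an orientation-preserving isometry of $\Sp$, so the theorem also applies to $\iota\circ f_k\circ\iota$. Conjugating the result by $\iota$, we get maps that equal the identity on $B_1$ and $f_k$ outside $B_{1/(1-\delta)}$. They converge uniformly to the identity, so their Euclidean and spherical energies on the annulus in between are comparable. This gives (ii).
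\end{proof}

\subsection{Extension of deformations to the sphere}\label{S:ext}

Proposition~\ref{P:blow} concerns maps of the whole sphere. Under \ref{G3} this is no restriction.

\begin{thm}[Extension]\label{T:ext}
Assume \ref{G3}. For every $M<\infty$ there is $C<\infty$ with the following property. If $u\in W^{1,p}(B_4;\R^2)$ satisfies
\[
\sup_{B_4}|u-\id|\le\tfrac1{10},\qquad\int_{B_4}\Phi(\nabla u)\,dx\le M,
\]
then there is $\hat u\in\sM$ with $\hat u=u$ in $B_1$ and $I(\hat u)\le C$.
\end{thm}
{\it (The proof is given in Section~\ref{S:p2}.)}\smallskip

In the rest of this section $u$ is as in the theorem, and constants depend only on $\Phi$ and $M$. The first ingredient is an approximation with polynomial bounds. Its proof follows the classical grid construction; see \cite{BMC} for a related quantitative version.

\begin{lemma}[Approximation]\label{L:approx}
The map $u$ is injective on $B_3$. For every $0<\kappa\le\frac12$ there is an orientation-preserving homeomorphism $g$ of $\Sp$, with bi-Lipschitz constant at most $\kappa^{-C}$, such that $|g^{-1}\circ u-\id|\le\kappa$ on $\overline{B_2}$.
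\end{lemma}

For $1\le r\le2$ let $\sC(r)$ be the set of continuous $f\in W^{1,p}(\Sp;\Sp)$ such that
\[
f=u\ \text{ on }\overline{B_r},\qquad f(\Sp\setminus B_r)\cap u(B_r)=\emptyset.
\]
These maps have degree one, but they need not preserve orientation outside $B_r$. The second ingredient says that, by giving up an annulus of width $6w$, we can make the influence of this exterior part exponentially small.

\begin{lemma}[Shrinking the exterior]\label{L:step}
Let $r\ge1$, $0<w\le\frac1{12}$ and $r':=r+6w\le2$. There are an operator $S:\sC(r')\to\sC(r)$, an open set $O\supset B_r$ and a continuous map $\pi:O\to\Sp$ with $\pi=\id$ on $B_r$, such that:
\begin{enumerate}[label=(\roman*)]
\item For $x\in O$ the value $Sf(x)$ depends on $f\in\sC(r')$ only through $f(\pi(x))$. For $x\notin O$ it does not depend on $f$.
\item Almost everywhere outside $O$ we have $\Phi(D(Sf))\le w^{-C}$. Almost everywhere in $O$,
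\[
\Phi(D(Sf))\le w^{-C}\,\Phi(Df)\circ\pi,\qquad|D(Sf)|\le w^{-C}\,|Df|\circ\pi.
\]
\item Every Borel function $\xi\ge0$ satisfies
\[
\int_O\xi\circ\pi\,d\sigma\le w^{-C}\int_{B_{r'}}\xi\,d\sigma+w^{-C}e^{-c/w}\int_{\Sp\setminus B_{r'}}\xi\,d\sigma.
\]
\end{enumerate}
\end{lemma}

\subsubsection{Proofs}\label{S:p2}

We use the following theorem of Daneri and Pratelli \cite{DP}: \textit{every $L$-bi-Lipschitz map of the boundary of the unit square into $\R^2$ extends to a $CL^4$-bi-Lipschitz map of the square.}

We also need an exterior version. Let $D$ be a disc or a square centred at $0$, of diameter between $1$ and $10$. Consider an $L$-bi-Lipschitz embedding of $\partial D$ whose image surrounds $0$ and lies in $\{1/L\le|y|\le L\}$. Then it extends to a $CL^C$-bi-Lipschitz map of $\Sp\setminus D$ onto the exterior of the image curve, in the spherical metric. To see this, identify the closure of $\Sp\setminus D$ with the unit square by a bi-Lipschitz map, and compose with $y\mapsto1/y$ in the target.

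Finally, a homeomorphism of $\Sp$ that is $L$-bi-Lipschitz on each of finitely many closed sets covering $\Sp$ is $L$-bi-Lipschitz.

\begin{proof}[Proof of Lemma~\ref{L:approx}]
{\it Step 1. (H\"older bounds).} We argue as in \cite{Ball81}. The degree of $u$ is one over $B_{3.9}$. So $u^{-1}$ is defined a.e.\ in $B_{3.9}$ by Proposition~\ref{P:facts}. For $\varphi\in C_c^\infty(B_{3.9})$ we test $\operatorname{div}\operatorname{cof}\nabla u=0$ with $x_i\varphi(u)$ and change variables. This gives
\[
\int u^{-1}_i\,\partial_j\varphi\,dy=-\int\big((\nabla u)^{-1}\big)_{ij}\circ u^{-1}\,\varphi\,dy.
\]
By \ref{G3} we get $\int|\nabla u^{-1}|^q\,dy\le C_0M$, so $u^{-1}$ is H\"older continuous. The identity $u^{-1}(u(x))=x$ holds a.e., hence everywhere, in $B_{3.7}$. With $\vartheta=1-2/\min\{p,q\}$ we conclude that
\begin{equation}\label{eq:holder}
c|x-x'|^{1/\vartheta}\le|u(x)-u(x')|\le C|x-x'|^\vartheta\qquad\text{for }x,x'\in B_{3.7}.
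\end{equation}

\step{Step 2. (Embedding a grid).}
Divide $\Sigma=[-\frac52,\frac52]^2\subset B_{3.7}$ into squares of small side length $h$. Put $\rho=ch^{1/\vartheta}$, with $c$ small. By \eqref{eq:holder}, the discs $B_{3\rho}(u(x))$ around the images of the vertices are disjoint, and each meets only the images of the edges incident to $x$. Again by \eqref{eq:holder}, the parts of the images of different edges that lie outside all discs $B_{\rho/2}(u(x))$ are at distance at least $\rho':=c\rho^{1/\vartheta^2}$ from each other.

Let $t=\min\{\rho,\rho'\}/100$. For each vertex $x$ choose a closed axis-parallel square $S_x$, with centre and corners in $t\Z^2$, such that $B_\rho(u(x))\subset S_x\subset B_{2\rho}(u(x))$. For each edge $[x,x']$ choose a shortest nearest-neighbour path in $t\Z^2$ that joins $S_x$ to $S_{x'}$ and stays within distance $2t$ of $u([x,x'])$. It is simple, and it meets the squares only in its two endpoints. The paths for different edges are disjoint. Join the endpoints to the centres of the squares by straight segments, and parametrize each resulting arc over its edge with constant speed.

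This defines an embedding $g$ of the grid with $|g-u|\le Ch^\vartheta$. Its image consists of at most $Ct^{-2}$ segments with endpoints in $t\Z^2\cap B_5$. Any two of them are either at distance at least $ct^2$, or meet in an endpoint at an angle of at least $ct^2$. The speeds lie between $c\rho/h$ and $C/(th)$. Since $\rho$ and $t$ are bounded below by powers of $h$, the embedding is $h^{-C}$-bi-Lipschitz.

\step{Step 3. (Filling the faces).}
The boundary of a grid square is mapped to a Jordan curve of diameter at most $Ch^\vartheta$. The rest of the grid is connected and its image has diameter at least $1$, so this image lies outside the curve. Hence the interior of the curve is a face of the embedded graph. Likewise, the exterior of $g(\partial\Sigma)$ is a face. By Euler's formula there are no other faces.

We extend $g$ to each face by the theorem of Daneri and Pratelli and its exterior version. The result is an $h^{-C}$-bi-Lipschitz homeomorphism of $\Sp$ with $|g-u|\le Ch^\vartheta$ on $\Sigma$. For small $h$, a degree argument shows that $g$ preserves orientation and that $g(\Sigma)\supset u(\overline{B_2})$. For $x\in\overline{B_2}$ and $x'=g^{-1}(u(x))$ we then have $|u(x)-u(x')|=|g(x')-u(x')|\le Ch^\vartheta$. By \eqref{eq:holder}, $|x-x'|\le Ch^{\vartheta^2}$. It remains to take $h\simeq\kappa^{C}$.
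\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:step}]
Put $s=w^2/100$ and
\[
\mathcal A=\{r+2w\le|y|\le r+3w\},\qquad E=s\Z^2\cap\mathcal A,\qquad\eta=s/4.
\]
Let $\alpha,a,\lambda,\Lambda$ be as in Section~\ref{S:lift}, normalized by $\alpha(0)=0$.

\step{Step 1. (Bounds for the covering).} We claim that
\begin{equation}\label{eq:Lambda}
cs\le\Lambda\le C/s\ \text{ in }\D,\qquad\Lambda\le Cs\ \text{ on }a^{-1}(\mathcal A).
\end{equation}
Define $\varrho_E$ on $\C\setminus E$ by $\varrho_E(\alpha(z))|\alpha'(z)|=(1-|z|^2)^{-1}$. With $y=\alpha(z)$ we have
\[
\Lambda(z)\simeq\frac{b(y)}{(1+|y|^2)\,\varrho_E(y)}.
\]
A holomorphic map $\psi:\D\to\Sp$ with even local degree at each preimage of $E$ lifts through $\alpha$. By the Schwarz lemma it satisfies $\varrho_E(\psi)|\psi'|\le(1-|z|^2)^{-1}$. We apply this to $\psi(z)=e+sz^2$ for $e\in E$, and to M\"obius maps onto spherical discs of radius $cs$ that avoid $E$. This gives $\varrho_E(y)\le Cs^{-1}b(y)/(1+|y|^2)$, and hence $\Lambda\ge cs$.

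Applied to $\psi=\alpha$, the same principle gives $\varrho_E\ge\varrho_{E'}$ for every subset $E'\subset E$ with five points. Given $y$, let $e$ be a nearest point of $E$, and choose $E'\subset B_{10s}(e)$ with $e\in E'$. Then $E'=e+sE_0$, where $E_0$ is one of finitely many subsets of $\Z^2$ containing $0$. By compactness of the sphere and the behaviour at the branch points, $\varrho_{E_0}(\zeta)\ge c\max\{1,|\zeta|^{-1/2}\}/(1+|\zeta|^2)$. Scaling yields
\[
\varrho_E(y)\ge\frac{c\,s\,b(y)}{s^2+|y-e|^2}.
\]
Every point of $\mathcal A$ is within distance $Cs$ of $E$, so both upper bounds in \eqref{eq:Lambda} follow.

\step{Step 2. (The integral estimate).} We claim that, for Borel $\xi\ge0$,
\begin{equation}\label{eq:int}
\int_\D\xi\circ a\,dz\le w^{-C}\int_{B_{r'}}\xi\,d\sigma+w^{-C}e^{-c/w}\int_{\Sp\setminus B_{r'}}\xi\,d\sigma.
\end{equation}
Cover $\Sp$ by at most $w^{-C}$ discs $D$, each of which is either one of the $B_\eta(e)$, or a spherical disc of radius $cs$ that avoids $E$. Let $V$ be a component of $a^{-1}(D)$. The map $a:V\to D$ is onto and at most two-to-one. Lifting radial segments and using $\Lambda\ge cs$, we see that $V$ has hyperbolic diameter at most $C$. By \eqref{eq:ratio} and \eqref{eq:Lambda}, $\lambda$ varies on $V$ by at most a factor $w^{-C}$. Therefore $\int_V\xi\circ a\,dz\le w^{-C}|V|\int_D\xi\,d\sigma$, and summation over $V$ gives
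\[
\int_{a^{-1}(D)}\xi\circ a\,dz\le w^{-C}\,|a^{-1}(D)|\int_D\xi\,d\sigma.
\]
Suppose that $D$ meets $\Sp\setminus B_{r'}$. Then every path from $0$ to $a^{-1}(D)$ projects to a path that crosses $\mathcal A$. By \eqref{eq:Lambda} it has hyperbolic length at least $cw/s\ge c/w$. So $a^{-1}(D)$ lies within Euclidean distance $Ce^{-c/w}$ of $\partial\D$, and $|a^{-1}(D)|\le Ce^{-c/w}$. Summing over $D$ proves \eqref{eq:int}.

\step{Step 3. (Definition of $S$).}
Let $\kappa=c\eta$ with $c\le c_0$ small. Take $g$ from Lemma~\ref{L:approx} with accuracy $\kappa/2$. After composing $g$ with a $2$-bi-Lipschitz diffeomorphism supported in the discs $B_\eta(e)$, we may assume that $g^{-1}\circ u$ fixes $E$ pointwise and that $|g^{-1}\circ u-\id|\le\kappa$ on $\overline{B_2}$. The bi-Lipschitz constant of $g$ is at most $w^{-C}$.

For $f\in\sC(r')$ put $f_1=g^{-1}\circ f$. This map is injective on $B_{r'}$, and $f_1(B_{r'})\supset B_{r+5w}$ by degree. By the definition of $\sC(r')$, it maps $\Delta':=\Sp\setminus B_{r'}$ into $\Sp\setminus B_{r+5w}$. In particular $f_1^{-1}(e)=\{e\}$ for $e\in E$. So Lemma~\ref{L:lift} applies with $\Delta=\Sp\setminus\overline{B_{r+4w}}$, and gives a lift $\tilde f_1$.

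The set $\Sp\setminus B_{r+5w}$ has diameter at most $C\log(1/w)$ in the hyperbolic metric of $\Delta$. Parts (i) and (ii) of that lemma, \eqref{eq:Lambda} and the Schwarz lemma thus give $d_h(z,\tilde f_1(z))\le C\log(1/w)$ on $\D$. By \eqref{eq:ratio} and \eqref{eq:Lambda},
\begin{equation}\label{eq:poly}
w^{C}\le\lambda(z)/\lambda(\tilde f_1(z))\le w^{-C}.
\end{equation}

Let $\phi$ be the branch of $a^{-1}=\alpha^{-1}$ on $B_{r+3w/2}$ with $\phi(0)=0$. It is univalent, and $cs\le|\phi'(0)|\le1$ by \eqref{eq:Lambda} and the Schwarz lemma. By Koebe's theorems, $\phi$ is $w^{-C}$-bi-Lipschitz on $\overline{B_{r+w}}$, and $\phi(B_{r+w})\supset B_{cs}$. Extend $\phi|_{\overline{B_{r+w}}}$ to a $w^{-C}$-bi-Lipschitz homeomorphism $K$ of $\Sp$. We set
\[
Sf:=g\circ K^{-1}\circ\tilde f_1\circ K,\qquad O:=K^{-1}(\D),\qquad\pi:=a\circ K.
\]
Then $\pi=\id$ on $B_r$, and $Sf=g$ outside $O$. Property (i) follows from Lemma~\ref{L:lift}(i),(ii), since $f=u$ outside $\Delta'$. Property (ii) follows from \eqref{eq:chain}, \eqref{eq:poly} and \ref{G2}. Property (iii) follows from \eqref{eq:int}.

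\step{Step 4. ($Sf$ belongs to $\sC(r)$).}
For $y\in\overline{B_r}$ the geodesic from $y$ to $f_1(y)$ lies in $B_{r+w}$. Hence $\tilde f_1(\phi(y))=\phi(f_1(y))$, and so $Sf(y)=u(y)$.

Now suppose that $Sf(x)=u(y)$ for some $x\in\Sp$ and $y\in B_r$. Put $z=K(x)$. Then $\tilde f_1(z)=\phi(f_1(y))$. It follows that $z\in\D$ and $f_1(a(z))=f_1(y)$, and thus $a(z)=y$. So $z=\gamma\phi(y)$ for some $\gamma\in G$. As $\tilde f_1$ commutes with $G$, this $\gamma$ fixes the noncritical point $\phi(f_1(y))$. Therefore $\gamma=\id$ and $x=y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:ext}]
Let $w_m=2^{-m}/12$, $r_0=1$ and $r_{m+1}=r_m+6w_m$, so that $r_m\uparrow2$. Let $S_m:\sC(r_{m+1})\to\sC(r_m)$ and $\pi_m:O_m\to\Sp$ be given by Lemma~\ref{L:step}. Put $f_*=\id+\chi(u-\id)$, where $0\le\chi\le1$ is a cut-off function with $\chi=1$ on $B_{5/2}$ and support in $B_3$. Since $u$ is injective on $B_3$ and $|u-\id|\le\frac1{10}$, we have $f_*\in\sC(r)$ for all $r\in[1,2]$. For $m\le n$ we define, by downward recursion in $m$,
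\[
f_{n,n}=f_*,\quad f_{m,n}=S_mf_{m+1,n},\qquad Z_{n,n}=\Sp\setminus B_{r_n},\quad Z_{m,n}=\pi_m^{-1}(Z_{m+1,n}).
\]
By induction $Z_{m,n}\cap B_{r_m}=\emptyset$. Let $\xi_{m,n}$ be equal to $\Phi(Df_{m,n})$ outside $Z_{m,n}$, and to $1+|Df_{m,n}|^p$ on $Z_{m,n}$. Put $J_{m,n}=\int_\Sp\xi_{m,n}\,d\sigma$, and note that $J_{n,n}\le C$.

On $B_{r_{m+1}}$ we have $\xi_{m+1,n}=\Phi(Du)$. Hence Lemma~\ref{L:step}(ii),(iii) give
\[
J_{m,n}\le w_m^{-C}+\beta_mJ_{m+1,n},\qquad\sigma(Z_{m,n})\le\beta_m\,\sigma(Z_{m+1,n}),\qquad\beta_m:=w_m^{-C}e^{-c/w_m}.
\]
The factors $w_m^{-C}$ grow exponentially in $m$, whereas $\beta_m$ decays doubly exponentially. We conclude that
\[
\sup_nJ_{0,n}\le C,\qquad\sigma(Z_{0,n})\to0.
\]
In particular, $f_{0,n}$ is bounded in $W^{1,p}$. As $p>2$, a subsequence converges uniformly to some $\hat u\in W^{1,p}(\Sp;\Sp)$. This map has degree one and equals $u$ in $B_1$.

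For $n'\ge n$ we have $f_{n,n'}=u=f_{n,n}$ on $B_{r_n}$. By Lemma~\ref{L:step}(i) it follows that $f_{0,n'}=f_{0,n}$ outside $Z_{0,n}$. Thus $\hat u=f_{0,n}$ outside $Z_{0,n}$, and the differentials agree a.e.\ there. Therefore $\int_{\Sp\setminus Z_{0,n}}\Phi(D\hat u)\,d\sigma\le C$ for all $n$, and Fatou's lemma gives $I(\hat u)\le C$.
\end{proof}

\section{Nonconvex homogenization with the orientation constraint}\label{S:hom}

Section~\ref{S:quenched} contains the quenched homogenization theorem. In Section~\ref{S:mean} we deduce convergence of minimizers, and in Section~\ref{S:lsc} we specialize to homogeneous materials.

\subsection{Quenched homogenization}\label{S:quenched}

Recall from \cite{BM} that $V:\R^{2\times2}\to[0,\infty]$ is \textit{$W^{1,p}$-quasiconvex} if
\[
\int_{B_1}V(F+\nabla\varphi)\,dx\ge|B_1|\,V(F)\qquad\text{for all }F\in\R^{2\times2}\text{ and }\varphi\in W^{1,p}_0(B_1;\R^2).
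\]
Polyconvex functions have this property, as $p\ge2$. In addition to Assumptions~\ref{A:prob} and~\ref{A:Phi}, we consider $W:\Omega\times\R^{2\times2}\to[0,\infty]$ and assume:
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $W$ is measurable in $\omega$ and continuous in $F$.
\item\label{A2} There is $C$ with $\frac1C\Phi(F)-C\le W(\omega,F)\le C\Phi(F)$ for all $\omega$ and $F$.
\item\label{A3} $\Phi$ is $W^{1,p}$-quasiconvex.
\end{enumerate}
No convexity property of $W$ is required. For a bounded open set $U$ we define
\[
m_\eps(\omega,F,U):=\inf\Big\{\int_UW(\tau_{\frac x\eps}\omega,F+\nabla\varphi)\,dx\,:\,\varphi\in W^{1,p}_0(U;\R^2)\Big\}.
\]

\begin{lemma}[Multi-cell formula]\label{L:cell}
There are a deterministic function $W_{\hom}:\R^{2\times2}\to[0,\infty]$ and a set $\Omega_0$ of full probability such that
\[
\lim_{\eps\to0}m_\eps(\omega,F,B)=W_{\hom}(F)\,|B|\qquad\text{for all }\omega\in\Omega_0,\text{ all }F\text{ and all discs }B.
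\]
In particular \eqref{eq:cell} holds. The function $W_{\hom}$ is continuous on $\GL$, and $\frac1C\Phi-C\le W_{\hom}\le C\Phi$.
\end{lemma}

Let $Q\subset\R^2$ be open and bounded. We consider two classes $X$ of admissible deformations:
\begin{enumerate}
\item[(D)] $X=u_0+W^{1,p}_0(Q;\R^2)$, where $u_0$ is an orientation-preserving bi-Lipschitz homeomorphism of $\R^2$.
\item[(N)] $X=W^{1,p}(Q;\R^2)$. In this case we also assume \ref{G3}.
\end{enumerate}
On $X$ we define $\cE^\omega_\eps$ by \eqref{eq:energy}, and $\cE_{\hom}(u):=\int_QW_{\hom}(\nabla u)\,dx$.

\begin{thm}[Homogenization]\label{T:main}
Assume \ref{A1}--\ref{A3}. For every $\omega\in\Omega_0$, every $Q$, and $X$ as in (D) or (N), the following holds as $\eps\to0$.
\begin{enumerate}[label=(\roman*)]
\item (Liminf inequality.) If $u_\eps\in X$ and $u_\eps\weakto u$ in $W^{1,p}(Q;\R^2)$, then
\[
\liminf_{\eps\to0}\cE^\omega_\eps(u_\eps)\ge\cE_{\hom}(u).
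\]
\item (Recovery sequences.) For every $u\in X$ there are $u_\eps\in u+W^{1,p}_0(Q;\R^2)$ such that
\[
u_\eps\weakto u\ \text{ in }W^{1,p}(Q;\R^2),\qquad\cE^\omega_\eps(u_\eps)\to\cE_{\hom}(u).
\]
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Lemma~\ref{L:cell}]
If $\det F\le0$, then every competitor has infinite energy, because $\int_B\det(F+\nabla\varphi)\,dx=|B|\det F$. In this case we set $W_{\hom}(F)=\infty$.

Let $F\in\GL$. The energy is jointly measurable in $(\omega,\varphi)$, as one sees by truncating $W$. Since $\mathcal F$ is complete, the projection theorem shows that $m_\eps$ is measurable in $\omega$. So $m_1(\cdot,F,\cdot)$ satisfies the hypotheses of Theorem~\ref{T:erg}, and $m_\eps(\omega,F,U)=\eps^2m_1(\omega,F,U/\eps)$. This gives $\Omega_0$, and the limit for squares and for $F$ with rational entries.

Let $B$ be a disc and $U\supset B$ a square. Filling $B$ by finitely many squares, up to small measure, gives the upper bound for $B$. Filling $U\setminus\overline B$ in the same way and using subadditivity in $U$ gives the lower bound.

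Next let $F,F'$ lie in a compact subset of $\GL$, with $|F-F'|\le c\delta$ for some $\delta\in(0,1)$ and a small constant $c$. On the annulus between $B_r(x_0)$ and $B_{(1+\delta)r}(x_0)$ we interpolate between $F(x-x_0)$ and $F'(x-x_0)$ by a cut-off function. The gradient stays in a compact subset of $\GL$. Hence
\[
m_\eps\big(\omega,F',B_{(1+\delta)r}(x_0)\big)\le m_\eps\big(\omega,F,B_r(x_0)\big)+C\delta r^2.
\]
It follows that $W_{\hom}$ extends continuously from the rational matrices to $\GL$, and that the limit holds for all $F\in\GL$. The bounds follow from \ref{A2} and \ref{A3}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
{\it Step 1. (Reduction to maps of the sphere).}
Let $u_n\in X$ satisfy $u_n\weakto u$ and $\sup_n\int_Q\Phi(\nabla u_n)\,dx<\infty$. We claim that almost all of $Q$ is covered by countably many open sets with the following property: on each of them, a subsequence of $(u_n)$ coincides with a sequence that satisfies the hypotheses of Proposition~\ref{P:blow}.

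In case (D) we extend $u_n$ by $u_0$, which is a bi-Lipschitz map of $\Sp$. By Lemma~\ref{L:limit}, applied on a large disc, the extensions converge uniformly. They are homotopic to $u_0$, and they have bounded energy $I$. So the claim holds with the single set $Q$.

In case (N), Lemma~\ref{L:limit} and Proposition~\ref{P:facts} show that $u$ is differentiable at a.e.\ $x_1\in Q$, with $\nabla u(x_1)\in\GL$. For such $x_1$, small $\rho$ and large $n$, the maps
\[
y\mapsto\rho^{-1}\nabla u(x_1)^{-1}\big(u_n(x_1+\rho y)-u(x_1)\big)
\]
satisfy the hypotheses of Theorem~\ref{T:ext}, with $M$ independent of $n$. We extend them and undo the affine changes of variables. Thus $u_n$ agrees on $B_\rho(x_1)$ with a sequence in $\sM$ of bounded energy. As $p>2$, a subsequence converges uniformly, and the claim follows.

\step{Step 2. (Liminf inequality).}
We use the blow-up method of \cite{FM}. Let $\eps_n\to0$ and write $u_n=u_{\eps_n}$. We may assume that $\cE^\omega_{\eps_n}(u_n)$ converges to a finite limit, and that
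\[
\mu_n:=W(\tau_{\frac x{\eps_n}}\omega,\nabla u_n)\,dx\overset*\weakto\mu\qquad\text{in }Q.
\]
It suffices to show that the Lebesgue density of $\mu$ is at least $W_{\hom}(\nabla u)$ almost everywhere.

Fix one of the open sets from Step~1, together with its subsequence. Let $x_0$ be a point of this set at which $\mu$ has a density and Proposition~\ref{P:blow} applies. We use the notation of that proposition. Given $r_k\downarrow0$, we choose $n_k$ so large that, in addition,
\[
\mu_{n_k}(D_k)\le\mu(\overline{D_k})+r_k^3,\qquad m_{\eps_{n_k}}(\omega,F,D_k)\ge(W_{\hom}(F)-r_k)|D_k|.
\]
The map $v_k$ from Proposition~\ref{P:blow}(i) has affine boundary values. So $v_k-\ell$ is a competitor for $m_{\eps_{n_k}}(\omega,F,D_k)$, and \ref{A2} gives
\[
(W_{\hom}(F)-r_k)|D_k|\le\mu(\overline{D_k})+r_k^3+C\,C(x_0)\,\delta r_k^2.
\]
We divide by $|D_k|$, let $k\to\infty$, and then let $\delta\to0$. This proves (i).

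\step{Step 3. (Recovery sequences).}
If $\cE_{\hom}(u)=\infty$, we take $u_\eps=u$ and use (i). Otherwise $\int_Q\Phi(\nabla u)\,dx<\infty$ by Lemma~\ref{L:cell}. Fix $t\in(0,1)$. We apply Step~1 and Proposition~\ref{P:blow}(ii) to the constant sequence $u$, with $C(x_0)\delta\le t$, at Lebesgue points $x_0$ of $W_{\hom}(\nabla u)$. For a.e.\ $x_0\in Q$ this yields arbitrarily small discs $D\subset D^+\Subset Q$ centred at $x_0$, and maps $v'\in u+W^{1,p}_0(D^+;\R^2)$, such that $v'$ is affine on $D$ with gradient $F=\nabla u(x_0)$, and
\[
\int_{D^+\setminus D}\Phi(\nabla v')\,dx\le t|D^+|,\qquad W_{\hom}(F)|D|\le\int_{D^+}W_{\hom}(\nabla u)\,dx+t|D^+|.
\]
By Vitali's covering theorem we can select finitely many disjoint discs $D_i^+$ of this kind, with radii at most $t$, such that the integral of $\Phi(\nabla u)$ over $Q\setminus\bigcup_iD_i^+$ is at most $t$. Define
\[
u_{\eps,t}:=\begin{cases}u&\text{in }Q\setminus\bigcup_iD_i^+,\\ v_i'&\text{in }D_i^+\setminus D_i,\\ v_i'+\varphi_{i,\eps}&\text{in }D_i,\end{cases}
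\]
where $\varphi_{i,\eps}\in W^{1,p}_0(D_i;\R^2)$ attains $m_\eps(\omega,F_i,D_i)$ up to an error $\eps$. Lemma~\ref{L:cell} and \ref{A2} give
\[
\limsup_{\eps\to0}\cE^\omega_\eps(u_{\eps,t})\le\cE_{\hom}(u)+Ct(1+|Q|).
\]
By coercivity and the Poincar\'e inequality on each $D_i^+$, we also have $\limsup_{\eps\to0}\|u_{\eps,t}-u\|_{L^p}\le Ct$, with $C$ independent of $t$. A diagonal sequence $u_\eps=u_{\eps,t(\eps)}$ is bounded in $W^{1,p}$, converges to $u$ in $L^p$, and satisfies $\limsup_{\eps\to0}\cE^\omega_\eps(u_\eps)\le\cE_{\hom}(u)$. Together with (i), this proves (ii).
\end{proof}

\subsection{Minimizers and convergence in the mean}\label{S:mean}

The recovery sequences do not change boundary values, so mixed problems are covered as well. In case (D) let $X_0=X$. In case (N) let $Q$ be a connected Lipschitz domain, and let $X_0$ consist of the maps in $X$ that agree with a given map $u_0$ on a part of $\partial Q$ of positive length. Here we assume $\int_Q\Phi(\nabla u_0)\,dx<\infty$. The loads are described by a continuous linear functional $L$ on $W^{1,p}(Q;\R^2)$.

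\begin{cor}\label{C:min}
Assume \ref{A1}--\ref{A3}. Then $\cE_{\hom}-L$ attains its minimum $e_0$ on $X_0$. Let $\mathcal K$ be the set of its minimizers.
\begin{enumerate}[label=(\roman*)]
\item (Quenched convergence.) For $\omega\in\Omega_0$ we have $\inf_{X_0}(\cE^\omega_\eps-L)\to e_0$. Every sequence $u_\eps\in X_0$ with $(\cE^\omega_\eps-L)(u_\eps)\to e_0$ has a subsequence that converges weakly in $W^{1,p}$ to an element of $\mathcal K$.
\item (Convergence in the mean.) The infima also converge in $L^1(\Omega)$. If $u_\eps:\Omega\to X_0$ are measurable and $\langle(\cE^\omega_\eps-L)(u_\eps(\omega))\rangle\to e_0$, then $\dist_{L^p(Q)}(u_\eps,\mathcal K)\to0$ in probability.
\end{enumerate}
\end{cor}
\begin{proof}
By \ref{G1}, \ref{A2} and the Poincar\'e inequality, the functionals $\cE^\omega_\eps-L$ are coercive on the weakly closed set $X_0$, uniformly in $\eps$ and $\omega$. Their values at $u_0$ are uniformly bounded. Existence of a minimizer and (i) thus follow from Theorem~\ref{T:main} by the standard argument of $\Gamma$-convergence.

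The infima are uniformly bounded, and they are measurable as in Lemma~\ref{L:cell}. So they converge in $L^1(\Omega)$. In the situation of (ii), the nonnegative difference between $(\cE^\omega_\eps-L)(u_\eps(\omega))$ and the infimum therefore tends to zero in $L^1(\Omega)$. Every subsequence has a further subsequence along which it tends to zero almost surely. Along that subsequence, (i) gives $\dist_{L^p(Q)}(u_\eps,\mathcal K)\to0$ almost surely.
\end{proof}

\subsection{Lower semicontinuity and relaxation}\label{S:lsc}

Finally, we consider integrands that do not depend on $\omega$.

\begin{cor}\label{C:lsc}
Let $W:\R^{2\times2}\to[0,\infty]$ be continuous, and suppose that $1+W$ satisfies \ref{G1} and \ref{G2}. Let $X$ be as in (D), or as in (N) if $1+W$ also satisfies \ref{G3}. Put $\cE(u)=\int_QW(\nabla u)\,dx$.
\begin{enumerate}[label=(\roman*)]
\item If $W$ is $W^{1,p}$-quasiconvex, then $\cE$ is sequentially weakly lower semicontinuous on $X$, and $\cE-L$ attains its minimum on $X_0$.
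\item If $W$ satisfies \ref{A2} for some $\Phi$ as in Assumption~\ref{A:Phi} and \ref{A3}, then the sequentially weakly lower semicontinuous envelope of $\cE$ on $X$ is $\int_QW^{\rm qc}(\nabla u)\,dx$, where
\[
W^{\rm qc}(F):=\inf\Big\{\frac1{|B_1|}\int_{B_1}W(F+\nabla\varphi)\,dx\,:\,\varphi\in W^{1,p}_0(B_1;\R^2)\Big\}.
\]
\end{enumerate}
\end{cor}
\begin{proof}
Let $\Omega$ be a single point. Then $\cE^\omega_\eps=\cE$ for all $\eps$, and $W_{\hom}=W^{\rm qc}$ by scaling. So (ii) is Theorem~\ref{T:main}. For (i) we take $\Phi=1+W$, note that $W^{\rm qc}=W$, and apply Theorem~\ref{T:main}(i) and Corollary~\ref{C:min}.
\end{proof}

\begin{remark}[Sharpness]
By \cite{BM}, $W^{1,p}$-quasiconvexity is necessary for lower semicontinuity, already in the classes (D) with affine $u_0$. Part (i) therefore characterizes lower semicontinuity for these energies. In the plane, part (ii) dispenses with the hypothesis of \cite{CD} that the envelope be polyconvex.
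\end{remark}

\end{document}
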